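\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\wa}{e^{it\sqrt{-\Delta}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Divergence sets of the wave equation]{Divergence sets of the wave equation\\ in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the largest dimension of a set on which $\wa f$ fails to converge to $f\in H^s(\R^d)$ as $t\to0$. We show that the conjecture of Barcel\'o, Bennett, Carbery and Rogers is false for every $d\ge6$. We prove it for $d=4$, $s\ge3/4$, for $d=5$, $s\ge1$, and for $\frac12<s\le\frac d{2(d-1)}$ in all dimensions $d\ge 4$. In particular, the conjectured value $d-2$ for data of finite energy is correct exactly when $d\le5$.
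\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$. This paper concerns the behavior as $t\to0$ of
\[
\wa f(x)=(2\pi)^{-d}\int_{\R^d}e^{i(x\cdot\xi+t|\xi|)}\widehat f(\xi)\,d\xi,\qquad f\in H^s(\R^d).
\]
Following \cite{BBCR}, we define pointwise values as the limits, as $N\to\infty$, of $G_N*\wa f(x)$, where $G_N=N^dG(N\cdot)$ and $G$ is a Gaussian of integral one. A point $x$ lies outside the \emph{divergence set} $\mathfrak D_d(f)$ if these values exist for all small $t\ge0$ and $\wa f(x)\to f(x)$. Put
\[
\cD_d(s)=\sup_{f\in H^s(\R^d)}\dim_H\mathfrak D_d(f).
\]
This quantity equals $d$ for $s\le1/2$ and vanishes for $s>d/2$. For the remaining range, Ham, Ko and Lee \cite{HKL} state the following conjecture, which originates in the work of Barcel\'o, Bennett, Carbery and Rogers \cite{BBCR}.

\begin{conj}\label{conj}
If $d\ge3$ and $1/2<s\le d/2$, then $\cD_d(s)=\max(d-2s,\ d+2-4s)$.
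\end{conj}

It is known that $\cD_d(s)$ is at least the conjectured value \cite{BBCR}. Ham, Ko and Lee proved the conjecture for $d=3$. For $d\ge 4$, using estimates from \cite{CHL,H1}, they obtained
\begin{equation}\label{old}
\cD_d(s)\le
\begin{cases}
d-2s,&\frac{d+1}4\le s\le\frac d2,\\[2pt]
\frac{3d+1}2-4s,&\frac d4\le s\le\frac{d+1}4,\\[2pt]
d-\frac{(2s-1)(d-1)}{d-2},&\frac12<s\le\frac d4.
\end{cases}
\end{equation}
Du, Harris and Li \cite{DHL} recently improved the last line by polynomial partitioning. Their bound gives the conjecture for $d=4$ and $s\le11/20$. No other case with $d\ge4$ and $s<(d+1)/4$ appears to have been decided. Our main result is as follows.

\begin{thm}\label{main}
Let $d\ge4$.
\begin{enumerate}
\item[(i)] For $1/2<s\le d/4$,
\[
\cD_d(s)\le\max\Big(d+2-4s,\ (d+1)\Big(1-\frac{2s}d\Big)\Big).
\]
Hence Conjecture \ref{conj} holds for $\frac12<s\le\frac d{2(d-1)}$.
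\item[(ii)] We have $\cD_d(s)=d-2s$ for $\frac{d-1}4\le s\le\frac d2$ if $d\equiv5\pmod8$, and for $\frac d4\le s\le\frac d2$ if $d\equiv4,6\pmod8$. If $d\equiv4\pmod 8$, then also $\cD_d(s)\le\frac{3d}2-4s$ for $\frac{d-1}4\le s<\frac d4$. Hence Conjecture \ref{conj} holds for $d=4$, $s\ge3/4$ and for $d=5$, $s\ge1$.
\item[(iii)] If $d\ge6$, Conjecture \ref{conj} is false for every $s$ with $\frac{d-2}{2(d-3)}<s<\frac{d-1}4$.
\end{enumerate}
\end{thm}

Thus $\cD_d(1)=d-2$ if and only if $d\le5$. When $d\equiv5\pmod8$, the identity $\cD_d(s)=d-2s$ holds if and only if $s\ge(d-1)/4$. The bound in (i) is strictly smaller than that of \cite{DHL} throughout $1/2<s<d/4$, except where the latter is already sharp.

We do not determine $\cD_d$ completely. The table shows, for the first three dimensions, the ranges of $s$ in which the conjecture is now decided and those in which it stays open.
\[
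\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
d&\text{known before}&\text{true}&\text{false}&\text{open}\\ \hline
4&(\frac12,\frac{11}{20}]\cup[\frac54,2]&(\frac12,\frac23]\cup[\frac34,2]&&(\frac23,\frac34)\\
5&[\frac32,\frac52]&(\frac12,\frac58]\cup[1,\frac52]&&(\frac58,1)\\
6&[\frac74,3]&(\frac12,\frac35]\cup[\frac32,3]&(\frac23,\frac54)&(\frac35,\frac23]\cup[\frac54,\frac32)
\end{array}
\]

\subsection{Estimates with respect to general measures}
All measures are nonnegative Borel measures. We write $\|\nu\|$ for the total mass and
\[
\langle\nu\rangle_\alpha=\sup_{z,\,r>0}r^{-\alpha}\nu(B(z,r)),\qquad
I_\alpha(\nu)=\iint|z-z'|^{-\alpha}\,d\nu(z)\,d\nu(z').
\]
As in \cite{HKL}, the upper bounds come from estimates against measures in space-time. We prove two of them, for Schwartz functions $f$.

\begin{thm}\label{strich}
Let $0<\alpha\le d$ and $s>\max\big(\frac{d+2-\alpha}4,\frac{d(d+1-\alpha)}{2(d+1)}\big)$. Then, for all measures $\nu$ on $\R^d\times[0,1]$,
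\[
\|\wa f\|_{L^2(d\nu)}\lesssim\langle\nu\rangle_\alpha^{1/2}\|f\|_{H^s}.
\]
\end{thm}

The condition $s\ge(d+2-\alpha)/4$ is necessary \cite{CHL}, so this is sharp up to the endpoint for $\alpha\ge d-\frac2{d-1}$. The proof uses the induction by decoupling and rescaling of Du and Zhang \cite{DZ}, which Harris \cite{H1} adapted to the cone. In that scheme there is a loss when the measure concentrates on planks. We show that it cannot do so in many transversal directions at once, and we use this to pass through the decoupling exponents of all intermediate dimensions.

\begin{thm}\label{energy}
For finite measures $\nu$ on $\R^d\times[0,1]$, the estimate
\begin{equation}\label{en}
\int|\wa f|\,d\nu\lesssim I_\beta(\nu)^{1/2}\|f\|_{H^s}
\end{equation}
holds in each of the following cases:
\begin{enumerate}
\item[(a)] $d\equiv5\pmod8$, $\frac{d-1}4\le s<\frac{d+1}4$, $\beta=d-2s$;
\item[(b)] $d\equiv4,6\pmod8$, $\frac d4\le s<\frac{d+1}4$, $\beta=d-2s$;
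\item[(c)] $d\equiv4\pmod8$, $\frac{d-1}4\le s<\frac d4$, $\beta=\frac{3d}2-4s$.
\end{enumerate}
\end{thm}

The proof is elementary. The relevant kernel is singular on the light cone, but in these dimensions its singular part is negative, so it can be discarded when we integrate against a positive measure. The model for this argument is the use of the sign of a Gauss sum in finite field restriction theory, as in the work of Koh, Lee and Pham \cite{KLP}.

\subsection{A maximal principle}
Let $\mathcal Mf(x)=\sup_{0<t<1}|\wa f(x)|$. For $d\ge6$, lattice examples show that the fractal Strichartz estimates corresponding to Conjecture \ref{conj} fail; see \cite[Section 2]{DHL}, which builds on \cite{Du}. By a theorem of Harris \cite{H2}, the estimates for $\mathcal M$ then fail too. It is pointed out in \cite{DHL} that this leaves the conjecture undecided, because Stein's maximal principle \cite{Stein} was not available for fractal measures. We prove such a principle.

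\begin{thm}\label{principle}
Let $1/2<s<d/2$ and $\cD_d(s)<\alpha<d$. Then, for all Schwartz functions $f$ and all probability measures $\mu$ on the closed unit ball of $\R^d$,
\begin{equation}\label{cap}
\inf_{\supp\mu}\mathcal Mf\lesssim I_\alpha(\mu)^{1/2}\|f\|_{H^s}.
\end{equation}
\end{thm}

Restricting $\mu$ to level sets of $\mathcal Mf$, we deduce that $\mathcal M$ maps $H^s$ to $L^{2,\infty}(d\mu)$ whenever $\mu$ is supported in the unit ball and $\langle\mu\rangle_{\alpha'}<\infty$ for some $\alpha'>\cD_d(s)$. For the Schr\"odinger equation, particular examples were turned into divergence sets in \cite{EP} by mass transference.

\section{Proof of Theorem \ref{strich} and Theorem \ref{energy}}

\subsection{Proof of Theorem \ref{strich}}
Put
\[
n=d+1,\qquad c=n-\alpha\ge1,\qquad\kappa=\min\Big(\frac cn,\frac{c-1}2\Big).
\]
The hypothesis on $s$ is then $2s>c-\kappa$. Below, exponents denoted by $C$ depend only on $d$. Let $B$ be the unit ball of $\R^n$, and let $\phi$ be the multiple of $(1+|z|)^{-n-1}$ with integral one. If $\widehat F$ is supported in a fixed ball, then $|F|\lesssim|F|*\phi$ and $|F|^2\lesssim|F|^2*\phi$.

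For $\eta\in\R^{d-1}$ let $\Xi(\eta)=(1,\eta,|\eta|^2)$, and set
\[
\Gamma_R=\{a\,\Xi(\eta)+be_n:\ 1\le a\le2,\ \eta\in[0,1)^{d-1},\ |b|\le1/R\}.
\]
Writing $z=(z_1,z',z_n)$, define the linear map $M_{\eta,L}$ by
\[
M_{\eta,L}^{-1}z=\big(z\cdot\Xi(\eta),\ L^{-1}(z'+2z_n\eta),\ L^{-2}z_n\big).
\]
Then
\begin{equation}\label{group}
M_{\eta,L}z\cdot\Xi(\eta+\tilde\eta/L)=z\cdot\Xi(\tilde\eta),\qquad M_{\eta,K}M_{\tilde\eta,L}=M_{\eta+\tilde\eta/K,\,KL}.
\end{equation}
For dyadic $\rho,L\ge1$, a \emph{$(\rho,L)$-plank of direction} $\eta\in[0,1)^{d-1}$ is a translate $T$ of $\rho M_{\eta,L}B$. It has volume $\sim(\rho L)^n$ and diameter $O(\rho L^2)$. It lies within $O(\rho)$ of a hyperplane normal to $\Xi(\eta)$, and within $O(\rho L)$ of a line parallel to $(|\eta|^2,-2\eta,1)$. For $2\le m\le n$ and $w\ge0$ let
\[
\|w\|_{m,R}=\sup\Big(\rho^cL^{m\kappa}\frac1{|T|}\int_Tw^{m/2}\Big)^{2/m},
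\]
the supremum being over all $(\rho,L)$-planks with $\rho L^2\le R$. This norm is translation invariant.

\begin{prop}\label{key}
Let $2\le m\le n$, $R\ge1$ and $\supp\widehat F\subset\Gamma_R$. Then for every $\epsilon>0$,
\[
\int|F|^2w\lesssim_\epsilon R^{-\kappa+\epsilon}\|w\|_{m,R}\|F\|_2^2.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{strich}]
Let $\langle\nu\rangle_\alpha=1$. Choose a Schwartz function $\chi(t)$ with $|\chi|\ge1$ on $[0,1]$ and with small Fourier support, and let $u=\chi(t)\wa f$. Bounded frequencies are handled by $|u|^2\lesssim|u|^2*\phi$ and $\nu*\phi\lesssim1$.

By a Littlewood--Paley decomposition, a finite partition and a rotation, we may assume that $\widehat f$ is supported in a ball of radius a small multiple of $\lambda$, at distance $\lambda\gg1$ from the origin. A fixed linear change of variables and a dilation by a factor $\sim\lambda$ turn $u$ into a function $F$ with $\supp\widehat F\subset\Gamma_R$, $R\sim\lambda$, and $\|F\|_2^2\sim\lambda^n\|f\|_2^2$. They turn $\nu$ into a measure $\tilde\nu$ with $\langle\tilde\nu\rangle_\alpha\lesssim\lambda^{-\alpha}$.

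Let $w=\tilde\nu*\phi$. A $(\rho,L)$-plank is covered by $O(L)$ balls of radius $\rho L$, so the average of $w$ on it is $O(\lambda^{-\alpha}\rho^{-c}L^{1-c})$. As $2\kappa\le c-1$, this gives $\|w\|_{2,R}\lesssim\lambda^{-\alpha}$. Therefore
\[
\int|\wa f|^2d\nu\lesssim\int|F|^2w\lesssim\lambda^{c-\kappa+\epsilon}\|f\|_2^2,
\]
and we sum over dyadic $\lambda$.
\end{proof}

The proposition needs two lemmas. Let $K$ be a large dyadic number. We use $\tau$ for the dyadic cubes of side $K^{-1}$ in $[0,1)^{d-1}$, and $\theta$ for those of side $K^{-3n}$. We call $\theta_1,\dots,\theta_m$ \emph{transversal} if their lower corners $\eta_j$ satisfy $|\Xi(\eta_1)\wedge\dots\wedge\Xi(\eta_m)|\ge K^{-2n}$. The wedge product is then $\gtrsim K^{-2n}$ for all $\eta_j\in\theta_j$.

We will use the multilinear Kakeya inequality in the form given in \cite[Theorem 1]{CV}. It implies that if $\mathbb T_1,\dots,\mathbb T_m$, $2\le m\le n$, are families of tubes of radius one in $\R^n$, and the directions of any tubes $T_j\in\mathbb T_j$ have wedge product at least $\delta$, then
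\begin{equation}\label{kak}
\int\prod_{j=1}^m\Big(\sum_{T\in\mathbb T_j}1_T\Big)^{\frac1{m-1}}\lesssim\Big(\delta^{-1}\prod_{j=1}^m\#\mathbb T_j\Big)^{\frac1{m-1}}.
\end{equation}

\begin{lem}\label{geom}
Let $3\le m\le n$ and $R\ge2$. Suppose that $\mu(B(z,r))\lesssim r^\alpha$ for $z\in\R^n$ and $1\le r\le R$. Then there are Borel sets $Y_\theta\subset\R^n$ with the following properties.
\begin{enumerate}
\item[(1)] If $T$ is a $(\rho,L)$-plank with direction in $\theta$ and $\rho L^2\le R$, then
\[
\mu(T\cap Y_\theta)\lesssim(K\log R)^C\rho^\alpha L^{n-m\kappa}.
\]
\item[(2)] For each $z$, the set $\{\theta:z\notin Y_\theta\}$ is a union of $O(\log^2R)$ families, none of which contains a transversal $m$-tuple.
\end{enumerate}
\end{lem}

\begin{proof}
We first check that
\begin{equation}\label{num}
m\kappa\le c-\frac{\min(c,n-m)}m .
\end{equation}
This is clear for $m=n$. For $m\le n-2$ it follows from $\kappa\le c/n$ and $m^2\le n(m-1)$. For $m=d$ and $c\ge1+1/d$ we have $d\kappa\le c-c/n\le c-1/d$. For $m=d$ and $c<1+1/d$ we have $d\kappa<1/2\le c-1/d$.

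Each plank in (1) meets $O(1)$ cubes of a grid of side $R$, so we may work in a single such cube $Z_0$. Let $\mu'\le\mu|_{Z_0}$, fix $(\rho,L)$, and put $A=D\rho^\alpha L^{n-m\kappa}$, where $D\ge1$ is chosen below. For each $\theta$, select $(\rho,L)$-planks with direction in $\theta$ one after another, each covering new $\mu'$-mass greater than $A$, for as long as this is possible. Let $H_\theta$ be their union. Then
\begin{equation}\label{light}
\mu'(T\setminus H_\theta)\le A
\end{equation}
for every $(\rho,L)$-plank $T$ with direction in $\theta$. We claim that, for transversal $\theta_1,\dots,\theta_m$,
\begin{equation}\label{small}
\mu'(H)\lesssim K^CD^{-1}\|\mu'\|,\qquad H=H_{\theta_1}\cap\dots\cap H_{\theta_m}.
\end{equation}

By scaling we may take $\rho=1$. Let $P$ be a cube of side $L^2$, and let $P^*$ be a large fixed dilate of it. For each $j$, at most $N=\mu'(P^*)/A$ of the planks selected for $\theta_j$ meet $P$. Divide $P$ into cubes $q$ of side $L$, and let $n_j(q)$ be the number of these planks that meet $q$. Inside $q$, the intersection of $m$ planks, one for each $j$, is covered by $O(K^CL^{n-m})$ unit balls. Hence
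\begin{equation}\label{cell}
\mu'(H\cap q)\lesssim\min\Big(L^\alpha,\ K^CL^{n-m}\prod_jn_j(q)\Big).
\end{equation}
Take the geometric mean of the two bounds, with weight $1/m$ on the second. Since $\sum_qn_j(q)\lesssim LN$, H\"older's inequality gives
\[
\mu'(H\cap P)\lesssim K^C\,\frac{L^{\alpha+c/m}}A\,\mu'(P^*).
\]
Now use the weight $1/(m-1)$ instead. By \eqref{kak}, applied to tubes of radius $O(L)$, we have $\sum_q\prod_jn_j(q)^{1/(m-1)}\lesssim K^CN^{m/(m-1)}$. Together with $\mu'(P^*)\lesssim L^{2\alpha}$, this gives
\[
\mu'(H\cap P)\lesssim K^C\Big(\frac{L^{\alpha+(n-m)/m}}A\Big)^{\frac m{m-1}}\mu'(P^*).
\]
By \eqref{num}, one of these two bounds is $O(K^CD^{-1}\mu'(P^*))$. Summing over $P$ proves \eqref{small}.

There are $O(K^C)$ tuples and $O(\log^2R)$ pairs $(\rho,L)$. So we can choose $D\lesssim(K\log R)^C$ such that the union $Z(\mu')$ of all the sets $H$ has $\mu'$-measure at most $\|\mu'\|/2$. Define $Z_{i+1}=Z_i\cap Z(\mu|_{Z_i})$. Then $\mu(Z_I)\le1$ for some $I=O(\log R)$. Let $H_\theta^{i,\rho,L}$ be the set $H_\theta$ constructed from $\mu|_{Z_i}$ and $(\rho,L)$, and put
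\[
Y_\theta=Z_I\cup\bigcup_{i<I}\Big((Z_i\setminus Z_{i+1})\setminus\bigcup_{\rho,L}H_\theta^{i,\rho,L}\Big).
\]
Property (1) follows from \eqref{light} and $A\ge1$. If $z\in Z_i\setminus Z_{i+1}$, none of the families $\{\theta:z\in H_\theta^{i,\rho,L}\}$ contains a transversal $m$-tuple. This gives (2).
\end{proof}

Call a family $\cT$ of cubes $\tau$ \emph{$m$-narrow} if there is an $m$-dimensional subspace $V$ such that each $\tau\in\cT$ contains a point $\eta$ with $\dist(\Xi(\eta),V)\le K^{-2}$. The next lemma is narrow decoupling for the cone. The case $m=d-1$ is in \cite[Section 2]{H1}, and we include a proof for all $m$.

\begin{lem}\label{narrow}
Let $2\le m\le n$, $p=2m/(m-2)$, and let $\cT$ be $m$-narrow. If $\widehat{F_\tau}$ is supported within $O(K^{-2})$ of $\{a\,\Xi(\eta):1\le a\le2,\ \eta\in\tau\}$, then
\[
\Big\|\sum_{\tau\in\cT}F_\tau\Big\|_p\lesssim_\epsilon K^\epsilon\Big(\sum_{\tau\in\cT}\|F_\tau\|_p^2\Big)^{1/2}.
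\]
\end{lem}

\begin{proof}
For $m=n$ this is the decoupling theorem for the cone \cite[Theorem 1.2]{BD}. We reduce to that theorem in $\R^m$.

Let $r$ be the diameter of the set of points $\eta$ in the definition of narrowness, and let $\eta_0$ be one of them. We may assume that $rK$ is large, since otherwise $\#\cT=O(1)$. The linear map taking $\Xi(\eta_0+r\eta)$ to $\Xi(\eta)$ has norm $O(r^{-2})$. Applying it and replacing $K$ by $rK$, we may assume that $r=1$, the distances to $V$ now being $O(K^{-2})$.

The Lorentz form $|\xi'|^2-\xi_1\xi_n$ takes the value $-|\eta-\tilde\eta|^2$ at $\Xi(\eta)+\Xi(\tilde\eta)$. So $V$ contains a vector of size $O(1)$ at which this form is at most $-1/2$. Hence there is a linear map, bounded with bounded inverse, that takes the cone to
\[
\{(\xi,\zeta,\sigma)\in\R^{m-1}\times\R^{n-m}\times\R:\ \sigma=|(\xi,\zeta)|\}
\]
and takes $V$ to $\{\zeta=0\}$. On the new Fourier supports $|\zeta|\lesssim K^{-1}$, so $\sigma=|\xi|+O(K^{-2})$. Moreover $\xi/|\xi|$ lies in caps of size $O(K^{-1})$, one for each $\tau$, which have bounded overlap.

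If $m=2$, it follows that $\#\cT=O(1)$. If $m\ge3$, freeze the variable dual to $\zeta$, decouple in $\R^m$, and integrate using Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We use downward induction on $m$. Fix $\epsilon$ and $K$, let $p=2m/(m-2)$, and define
\[
\cA F(z)=\|F(z+K^2\,\cdot)\|_{L^p(B)}.
\]
Let $j$ run over $n^{-1}\mathbb Z^n$. The local constancy inequalities give
\begin{equation}\label{compare}
|F(z)|\lesssim K^C\sum_j\phi(j)\cA F(z+K^2j),\qquad(\cA F)^2\lesssim K^C|F|^2*\phi.
\end{equation}
Let $\cC(R)$ be the least constant such that $\int(\cA F)^2w\le\cC(R)\|w\|_{m,R}\|F\|_2^2$ for all $w$ and all $F$ with $\supp\widehat F\subset\Gamma_R$. Since $w*\phi\lesssim\|w\|_{m,R}$, we always have $\cC(R)\lesssim K^C$. We will show that for $R\ge K^2$,
\begin{equation}\label{rec}
\cC(R)\lesssim_\epsilon(\log R)^C\big(K^{\epsilon-2\kappa}\,\cC(R/K^2)+K^CR^{-\kappa+\epsilon}\big).
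\end{equation}
Given a large $R$, take $K\sim R^\epsilon$ and iterate \eqref{rec} $O(1/\epsilon)$ times with this fixed $K$. This gives $\cC(R)\lesssim_\epsilon R^{-\kappa+C\epsilon}$, and the proposition follows from \eqref{compare}.

To prove \eqref{rec}, let $\|w\|_{m,R}=1$. Write $F=\sum_\tau F_\tau$, where $\widehat{F_\tau}$ is the restriction of $\widehat F$ to $\{\xi'/\xi_1\in\tau\}$. If $m=n$, let $Y_\tau=\emptyset$. If $m<n$, apply Lemma \ref{geom}, with $m+1$ in place of $m$, to the measure $w^{m/2}dz$, and let $Y_\tau=\bigcap_{\theta\subset\tau}Y_\theta$.

Suppose that a family of cubes $\theta$ has no transversal $(m+1)$-tuple. Choose corners $\eta$ successively, each with $\Xi(\eta)$ at distance more than $K^{-2}$ from the span of the earlier vectors. This process stops after at most $m$ choices, so all the vectors $\Xi(\eta)$ lie within $K^{-2}$ of an $m$-dimensional subspace. Hence, for each $z$, the set $\{\tau:z\notin Y_\tau\}$ is a disjoint union of $O(\log^2R)$ families that are $m$-narrow.

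For each of these families, apply Lemma \ref{narrow} to the functions $\psi((\cdot-z)/K^2)F_\tau$, where $\psi$ is a Schwartz function with $|\psi|\ge1$ on $B$ and $\supp\widehat\psi\subset B$. Use the triangle inequality for the other $\tau$. We get
\begin{equation}\label{split}
\cA F(z)^2\lesssim_\epsilon K^\epsilon(\log R)^C\sum_{\tau,j}\phi(j)\cA F_\tau(z+K^2j)^2+K^C\sum_\tau1_{Y_\tau}(z)\cA F_\tau(z)^2.
\end{equation}

Fix $\tau$, with lower corner $\eta$, and put $M=M_{\eta,K}$ and $\tilde F=F_\tau\circ M$. By \eqref{group}, the Fourier transform of $\tilde F$ is supported in $\Gamma_{R/K^2}$, and $M$ maps $(\rho,L)$-planks to $(\rho,KL)$-planks with direction in $\tau$. Consequently
\[
W(z):=\|w(M(z+K^2\,\cdot))\|_{L^{m/2}(B)}\quad\text{satisfies}\quad\|W\|_{m,R/K^2}\lesssim K^{-2\kappa}.
\]
We have $\cA F_\tau(M(z+K^2v))=\|\tilde F(z+K^2(v+M^{-1}y))\|_{L^p_y(B)}$ and $\|M^{-1}\|\lesssim1$. So the $L^p_v(B)$ norm of this expression is $\lesssim\sum_{|j|\le C}\cA\tilde F(z+K^2j)$. Substitute $M(z+K^2v)$ for the variable of integration, average over $v\in B$, and apply H\"older's inequality in $v$ with $2/m+2/p=1$. This yields
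\begin{align*}
\int(\cA F_\tau)^2w&\lesssim\det M\sum_{|j|\le C}\int\cA\tilde F(z+K^2j)^2\,W(z)\,dz\\
&\lesssim K^{-2\kappa}\,\cC(R/K^2)\|F_\tau\|_2^2.
\end{align*}
The same holds for all translates of $w$. This bounds the contribution of the first term in \eqref{split}.

The second term occurs only if $m<n$. Let $h=(w1_{Y_\tau})*\phi$. Then $h\lesssim1$, so by Jensen's inequality
\[
h^{(m+1)/2}\lesssim h^{m/2}\le(w^{m/2}1_{Y_\tau})*\phi.
\]
Property (1) of Lemma \ref{geom} therefore gives $\|h\circ M\|_{m+1,R/K^2}\lesssim(K\log R)^C$. By \eqref{compare}, and the proposition for $m+1$ applied to $\tilde F$,
\[
\int_{Y_\tau}(\cA F_\tau)^2w\lesssim K^C\int|F_\tau|^2h\lesssim_\epsilon(K\log R)^CR^{-\kappa+\epsilon}\|F_\tau\|_2^2.
\]
Since $\sum_\tau\|F_\tau\|_2^2=\|F\|_2^2$, we obtain \eqref{rec}.
\end{proof}

\subsection{Proof of Theorem \ref{energy}}
The proof rests on a one-sided bound for the kernel
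\[
\mathcal K_\epsilon(x,t)=\int_{\R^d}\cos(x\cdot\xi+t|\xi|)\,e^{-\epsilon|\xi|}|\xi|^{-2s}\,d\xi.
\]

\begin{lem}\label{sign}
In cases {\rm(a)} and {\rm(b)}, $\mathcal K_\epsilon(z)\le C|z|^{-\beta}$, with $C$ independent of $\epsilon>0$.
\end{lem}

\begin{proof}
Polar coordinates give
\[
\mathcal K_\epsilon(x,t)=\Gamma(\beta)\operatorname{Re}\int_{\mathbb S^{d-1}}\big(\epsilon-i(t+x\cdot\omega)\big)^{-\beta}d\omega,
\]
which is $O(|t|^{-\beta})$ when $|t|\ge2|x|$. By homogeneity it remains to bound $\mathcal K_\epsilon$ from above when $|x|=1$.

Write $\beta=\frac{d-1}2+\gamma$ and $\frac{(d-1)\pi}4\equiv\pi+\varphi\pmod{2\pi}$. In case (a), $\varphi=0$ and $0<\gamma\le1$. In case (b), $\varphi=\pm\pi/4$ and $0<\gamma\le1/2$. In both cases
\begin{equation}\label{arg}
|\varphi|+\gamma\pi/2\le\pi/2.
\end{equation}
By the asymptotic expansion of the Bessel function $J_{(d-2)/2}$,
\[
\rho^{\frac{d-1}2}\int_{\mathbb S^{d-1}}e^{i\rho x\cdot\omega}d\omega=-c_0\cos(\rho-\varphi)+E(\rho),
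\]
where $c_0>0$, the function $E$ is bounded on $(0,\infty)$, and $E(\rho)=c_1\rho^{-1}\sin(\rho-\varphi)+O(\rho^{-2})$ for $\rho\ge1$. Therefore
\begin{align*}
\mathcal K_\epsilon(x,t)={}&-\frac{c_0\Gamma(\gamma)}2\sum_\pm\operatorname{Re}\Big[e^{-i\varphi}\big(\epsilon-i(1\pm t)\big)^{-\gamma}\Big]\\
&+\int_0^\infty\cos(t\rho)E(\rho)e^{-\epsilon\rho}\rho^{\gamma-1}\,d\rho.
\end{align*}
By \eqref{arg}, both real parts are nonnegative, so the first line is at most zero. If $\gamma<1$, the last integral is bounded because $E(\rho)\rho^{\gamma-1}$ is integrable. If $\gamma=1$, then $\varphi=0$, the function $E(\rho)-c_1\rho^{-1}\sin\rho$ is integrable, and
\[
\int_0^\infty\cos(t\rho)\frac{\sin\rho}\rho e^{-\epsilon\rho}\,d\rho=\frac12\sum_\pm\arctan\frac{1\pm t}\epsilon
\]
is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
Write $\widehat\nu(\xi,\sigma)=\int e^{i(x\cdot\xi+t\sigma)}d\nu$. In cases (a) and (b), Lemma \ref{sign} and the positivity of $\nu$ give
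\begin{equation}\label{dual}
\int|\widehat\nu(\xi,|\xi|)|^2|\xi|^{-2s}d\xi=\lim_{\epsilon\to0}\iint\mathcal K_\epsilon(z-z')\,d\nu(z)\,d\nu(z')\lesssim I_\beta(\nu).
\end{equation}
By the Cauchy--Schwarz inequality, $|\int\wa f\,d\nu|\lesssim I_\beta(\nu)^{1/2}\|f\|_{H^s}$. Apply this to the restrictions of $\nu$ to the four sets where $\wa f$ lies in a given quadrant of $\mathbb C$. This proves \eqref{en}.

For case (c) we add a space variable. Let $a=2s-\frac{d-1}2\in[0,\frac12)$, and let $\omega$ be the probability measure on $\R$ with $\widehat\omega(\zeta)=(1+\zeta^2)^{-a/2}$. It is the Dirac mass if $a=0$. Otherwise $\omega*\omega$ has density $O(|y|^{2a-1})$. Since $\beta=\frac{d+2}2-2a$, we have $I_{(d+2)/2}(\nu\otimes\omega)\lesssim I_\beta(\nu)$ in either case.

Now $d+1\equiv5\pmod8$. So \eqref{dual} holds for $\nu\otimes\omega$ in space dimension $d+1$, with Sobolev exponent $d/4$:
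\[
\iint\big|\widehat\nu\big(\xi,\sqrt{|\xi|^2+\zeta^2}\big)\big|^2(1+\zeta^2)^{-a}(|\xi|^2+\zeta^2)^{-d/4}\,d\zeta\,d\xi\lesssim I_\beta(\nu).
\]
Keep only those $\zeta>0$ for which $\sqrt{|\xi|^2+\zeta^2}=|\xi|+b$ with $1\le b\le2$. There $\zeta\sim d\zeta/db\sim(1+|\xi|)^{1/2}$, so
\[
\int_1^2\!\!\int|\widehat\nu(\xi,|\xi|+b)|^2(1+|\xi|)^{-2s}\,d\xi\,db\lesssim I_\beta(\nu).
\]
With $\chi(t)=\int_1^2e^{itb}db$, it follows that $|\int\chi(t)\wa f\,d\nu|\lesssim I_\beta(\nu)^{1/2}\|f\|_{H^s}$. Since $|\chi|\sim1$ on $[0,1]$, splitting into quadrants gives \eqref{en} again.
\end{proof}

\section{Proof of Theorem \ref{principle} and Theorem \ref{main}}

We begin with the linearization argument of \cite{BBCR,HKL}, in a form that loses no derivatives. Let $\mu$ be a finite measure on $\R^d$ and $0<\alpha<d$. Given measurable functions $t(x)\in[0,1]$ and $N(x)\ge1$, define $\nu$ by
\begin{equation}\label{lin}
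\int\Phi\,d\nu=\iint\Phi(x-y,t(x))\,G_{N(x)}(y)\,dy\,d\mu(x).
\end{equation}
Since $\sup_NG_N*1_{B(x_0,r)}(x)\lesssim(1+|x-x_0|/r)^{-d}$, we have $\langle\nu\rangle_\alpha\lesssim\langle\mu\rangle_\alpha$. Also $\|\nu\|=\|\mu\|$.

\begin{lem}\label{upper}
Let $0<\alpha<d$. Suppose that $\int|\wa f|\,d\nu\lesssim\|f\|_{H^s}$ for all Schwartz $f$ and all $\nu$ on $\R^d\times[0,1]$ with $\|\nu\|\le1$ and $\langle\nu\rangle_\alpha\le1$. Then $\cD_d(s)\le\alpha$.
\end{lem}

\begin{proof}
Let $\mu$ be finite with $\langle\mu\rangle_\alpha<\infty$. By \eqref{lin} and density,
\[
\int\sup_{0\le t\le1,\ N\ge1}|G_N*\wa f|\,d\mu\lesssim_\mu\|f\|_{H^s},\qquad f\in H^s.
\]
Approximating $f$ by Schwartz functions, we see that for $\mu$-almost every $x$ the functions $G_N*\wa f(x)$ converge uniformly in $t\in[0,1]$. Their limit is then continuous in $t$. By Frostman's lemma, the Borel set where uniform convergence fails has dimension at most $\alpha$.
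\end{proof}

For $0<s<d/2$, the Fourier formula for the energy gives $\int|h|\,d\omega\lesssim I_{d-2s}(\omega)^{1/2}\|h\|_{H^s}$ for measures $\omega$ on $\R^d$. So \eqref{lin} with $t(x)=0$ shows that, if $d-2s<\alpha<d$ and $\mu$ is finite with $\langle\mu\rangle_\alpha<\infty$, then
\begin{equation}\label{trace}
\int\sup_{N\ge1}|G_N*h|\,d\mu\lesssim_\mu\|h\|_{H^s}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{principle}]
Note that $\alpha>\cD_d(s)\ge d-2s$. Assuming that \eqref{cap} fails, we construct a divergence set of dimension at least $\alpha$.

\emph{Step 1.} We claim that for every $A$ there are a Schwartz function $g$ and a probability measure $\omega$ on $\overline B(0,2)$ such that
\begin{equation}\label{block}
\|g\|_{H^s}\lesssim1,\qquad\langle\omega\rangle_\alpha\lesssim1,\qquad\mathcal Mg>A\ \text{ on }\supp\omega,
\end{equation}
with constants independent of $A$. We use random translations and signs, as in \cite{Stein}.

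Since $I_\alpha(\mu)\ge2^{-\alpha}$ for every $\mu$ in \eqref{cap}, we can choose $f$ and $\mu$ with $\|f\|_{H^s}=1$ and $\mathcal Mf>AJ^{1/2}$ on $\supp\mu$, where $J=\lceil I_\alpha(\mu)\rceil<\infty$. Let $y_1,\dots,y_J$ be independent and uniformly distributed in the unit ball. Let $\bar\mu$ be the average of the translates of $\mu$ by the $y_j$. As $\alpha<d$,
\[
\mathbb E\,I_\alpha(\bar\mu)\le J^{-1}I_\alpha(\mu)+O(1)\le C_1.
\]
Fix the $y_j$ so that $I_\alpha(\bar\mu)\le C_1$.

Let $g=J^{-1/2}\sum_j\pm f(\cdot-y_j)$ with independent random signs, so that $\mathbb E\|g\|_{H^s}^2=1$. If $x\in y_j+\supp\mu$, then flipping the $j$th sign shows that $\mathcal Mg(x)>A$ with probability at least $1/2$. Hence for some choice of signs
\[
\bar\mu\{\mathcal Mg>A\}-\tfrac14\|g\|_{H^s}^2\ge\tfrac14 .
\]
In particular $\|g\|_{H^s}^2\le3$. By Chebyshev's inequality, there is a compact set $E\subset\{\mathcal Mg>A\}$ with $\bar\mu(E)\ge1/10$ on which $\int|x-y|^{-\alpha}d\bar\mu(y)\le8C_1$. The normalized restriction $\omega$ of $\bar\mu$ to $E$ satisfies \eqref{block}.

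\emph{Step 2.} Let $Q$ be a dyadic cube of side $\ell\le1$, and let $A,\delta>0$. Then there are a Schwartz function $g_Q$, a finite set $T_Q\subset(0,\ell)$, and a probability measure $\omega_Q$ on $Q$ whose density is a dyadic step function, such that
\[
\|g_Q\|_{H^s}\le\delta,\qquad\langle\omega_Q\rangle_\alpha\lesssim\ell^{-\alpha},\qquad\max_{t\in T_Q}|\wa g_Q|>A\ \text{ on }\supp\omega_Q .
\]
The implicit constant does not depend on $Q$, $A$ or $\delta$. To see this, dilate \eqref{block} by $\ell/8$ and move it to the center of $Q$. This changes the norm by a factor depending only on $\ell$, and the height in \eqref{block} is arbitrary. By compactness, finitely many times suffice on a neighborhood of the support of the measure. Finally, average the measure over sufficiently small dyadic cubes.

\emph{Step 3.} Let $\mu_0$ be Lebesgue measure on $[0,1]^d$. Given $\mu_{j-1}$, choose a dyadic $\ell_j\le2^{-j}$ so small that the density of $\mu_{j-1}$ is constant on dyadic cubes of side $\ell_j$ and is at most $\ell_j^{\alpha-d}$. Put
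\[
\mu_j=\sum_Q\mu_{j-1}(Q)\,\omega_Q,
\]
the sum being over those cubes of side $\ell_j$ that have positive mass.

List the cubes of all generations, in order, as $Q_1,Q_2,\dots$. Write $g_i$ and $T_i$ for $g_{Q_i}$ and $T_{Q_i}$, and let $T_i^-=\{0\}\cup T_1\cup\dots\cup T_{i-1}$. At the cube $Q_i$ we apply Step 2 with
\[
\delta=2^{-i}/\#T_i^-,\qquad A=i+\sum_{l<i}\|\widehat{g_l}\|_1 .
\]
Then $f=\sum_ig_i$ belongs to $H^s$.

Let $Q'$ be a dyadic cube of side $r$. If $r\ge\ell_j$, then $\mu_j(Q')=\mu_{j-1}(Q')$. If $r<\ell_j$, then $\mu_j(Q')\lesssim\ell_j^\alpha(r/\ell_j)^\alpha=r^\alpha$. Thus $\langle\mu_j\rangle_\alpha\lesssim1$ uniformly in $j$. The supports of the $\mu_j$ decrease. So a weak limit point $\mu$ is a probability measure with $\langle\mu\rangle_\alpha<\infty$, and each point of $\supp\mu$ lies in $\supp\omega_{Q_i}$ for infinitely many $i$.

By \eqref{trace}, the function
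\[
\Sigma(x)=\sum_i\sum_{t\in T_i^-}\sup_{N\ge1}|G_N*\wa g_i(x)|
\]
is $\mu$-integrable. Let $x\in\supp\mu$ with $\Sigma(x)<\infty$. By dominated convergence, for $t=0$ and for every $t\in\bigcup_iT_i$ the value $\wa f(x)$ exists and equals $\sum_i\wa g_i(x)$. Whenever $x\in\supp\omega_{Q_i}$, there is therefore a time $t\in T_i$ with $|\wa f(x)|\ge i-\Sigma(x)$. These times tend to $0$, so $x\in\mathfrak D_d(f)$. Hence $\mathfrak D_d(f)$ has full $\mu$-measure and dimension at least $\alpha$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) The stated bound is less than $d$. Theorem \ref{strich} applies to every larger $\alpha<d$, so Lemma \ref{upper} gives the bound. The first term in the maximum is the larger one when $s\le\frac d{2(d-1)}$.

(ii) If $\beta<\alpha$, $\|\nu\|\le1$ and $\langle\nu\rangle_\alpha\le1$, then $I_\beta(\nu)\lesssim1$. So Theorem \ref{energy} and Lemma \ref{upper} give $\cD_d(s)\le\beta$. The range $s\ge(d+1)/4$ is covered by \eqref{old}, and the matching lower bounds are those of \cite{BBCR}.

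(iii) Let $\alpha_0$ be the conjectured value. In the stated range, $\frac{d+1}2<\alpha_0<d$. It suffices to check the strict inequality \eqref{cond} of Lemma \ref{lattice} at $\alpha=\alpha_0$, since it then holds for slightly larger $\alpha$.

For $s\ge1$ we have $\alpha_0=d-2s$, and \eqref{cond} holds with $m=d+1$. For $s<1$ we have $\alpha_0=d+2-4s$, and we take $m=d-1$. Then \eqref{cond} reads
\[
(d-1)(2-2s)<\min(d+3-8s,\ d-4s).
\]
As $d\ge6$, these two inequalities are equivalent to $s>\frac12$ and $s>\frac{d-2}{2(d-3)}$ respectively.
\end{proof}

\appendix
\section{}

Here we deduce lower bounds for $\cD_d(s)$ from Theorem \ref{principle}. The example is the one behind the bounds in \cite[Section 2]{DHL}, which adapts \cite{Du}. The idea of averaging over Lorentz transformations is due to Harris \cite{H2}.

\begin{lem}\label{lattice}
Let $m$ be an integer with $\max(5,\frac{d+1}2)\le m\le d+1$. Let $\frac{d+1}2\le\alpha\le d$ and $\frac12<s<\frac d2$. Then $\cD_d(s)\ge\alpha$ provided that
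\begin{equation}\label{cond}
2s<d-\alpha+\frac{\min(2\alpha-d-1,\ \alpha+m-d-1)}m .
\end{equation}
\end{lem}

For instance, $m=5$ gives $\cD_6(1)\ge13/3$, whereas the conjectured value is $4$.

\begin{proof}
Suppose that $\cD_d(s)<\beta<\alpha$. Let $k=d+1-m$ and $b=\max(0,\frac{\alpha-m}2)$, and define $a$ by $ma=\alpha-\frac k2-b$. Then $2a-1$ is the fraction in \eqref{cond}, and $1/2\le a<1$. For large $\lambda$ put $q=\lambda^a$ and
\[
\Lambda=\{p\in\mathbb Z^{m-1}:\ |p|\in\mathbb Z,\ \lambda/q\le|p|\le2\lambda/q\}.
\]
By Jacobi's theorem, an odd number $l\ge 1$ is a sum of four squares in at least $8l$ ways. Taking $|p|$ odd, and the last $m-5$ coordinates even and at most a small multiple of $|p|$, we find that $\#\Lambda\gtrsim(\lambda/q)^{m-2}$.

Write $\R^d=\R^{m-1}\times\R^k$, and let $\delta$ be a small constant. Let $Z$ be the set of points of $q^{-1}\mathbb Z^m$ within $\delta$ of $(0,1/2)\in\R^{m-1}\times\R$. Define
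\begin{align*}
\Omega&=\{(\xi',\xi''):\ \dist(\xi',2\pi q\Lambda)\le\delta,\ |\xi''|\le\delta\lambda^{1/2}\},\\
X&=\{(x',x'',t):\ \dist((x',t),Z)\le\delta/\lambda,\ |x''|\le\delta\lambda^{-1/2}\}.
\end{align*}
Choose a smooth function $\widehat g$ with $0\le\widehat g\le1_\Omega$ and $\int\widehat g\ge|\Omega|/2$. For $\xi\in\Omega$ and $(x,t)\in X$, the phase $x\cdot\xi+t|\xi|$ is within $O(\delta)$ of $2\pi\mathbb Z$. Hence $|\wa g|\gtrsim|\Omega|$ on $X$, while $\|g\|_{H^s}\lesssim\lambda^s|\Omega|^{1/2}$.

Let $\nu$ be normalized Lebesgue measure on $X$. For $r\le1$,
\[
\nu(B(z,r))\lesssim\max(r,q^{-1})^m\min(1,\lambda r)^m\min(1,\lambda^{1/2}r)^k.
\]
After division by $r^\alpha$, the right side is largest at one of $r=1,\ \lambda^{-1/2},\ \lambda^{-1}$. Therefore
\[
I_\beta(\nu)\lesssim\langle\nu\rangle_\alpha\lesssim\max\big(1,\ \lambda^{(\alpha-m)/2},\ \lambda^{\alpha-k/2}q^{-m}\big)=\lambda^b .
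\]

Since $\beta<d$, we have $\int_{|v|\le\delta}|x-tv|^{-\beta}dv\lesssim|(x,t)|^{-\beta}$. So for some $v$ with $|v|\le\delta$, the image of $\nu$ under $(x,t)\mapsto x-tv$ has $\beta$-energy $O(\lambda^b)$. Let $L_v$ be the Lorentz boost with velocity $v$. Its spatial component is $x-tv$ followed by a linear map close to the identity. Thus the spatial projection $\mu$ of the image of $\nu$ under $L_v$ satisfies $I_\beta(\mu)\lesssim\lambda^b$.

Moreover $L_vX\subset B(0,1)\times(0,1)$, and $(\wa g)\circ L_v^{-1}=\wa f$ for a Schwartz function $f$ with $\|f\|_{H^s}\sim\|g\|_{H^s}$. Hence $\mathcal Mf\gtrsim|\Omega|$ on $\supp\mu$. Theorem \ref{principle}, with exponent $\beta$, now gives
\[
(\lambda/q)^{m-2}\lambda^{k/2}\lesssim|\Omega|\lesssim\lambda^{b+2s}.
\]
Letting $\lambda\to\infty$, we get $2s\ge(m-2)(1-a)+\frac k2-b=d-\alpha+2a-1$. This contradicts \eqref{cond}.
\end{proof}

\end{document}
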